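\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
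\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Hida families of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge 7$ be prime, and let $A$ be a two-dimensional complete local
complete intersection over $\Z_p$, with residue field $\F_p$, which is
smooth away from its closed point. We prove that $A$ is the Hecke algebra
of a Hida family of squarefree tame level, and that the map to weight
space can be prescribed to any finite precision. We deduce that ordinary
components of eigencurves can have any genus, that the normalisation of a
Hida family can have arbitrarily large embedding dimension, and that every
smooth rigid curve over $\Q_p$ is covered by affinoids which occur as
subdomains of Hida families.
\end{abstract}
\maketitle

\section{Introduction}
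\subsection{}
A basic problem about $p$-adic modular forms is to decide which curves
occur as Hida families, or in algebraic terms, which rings occur as
components of the ordinary Hecke algebra. Hida (\cite{Hi}) proved that
this algebra is finite and flat over the Iwasawa algebra $\Lambda$, and the
work of Wiles and Taylor--Wiles (\cite{Wi}, \cite{TW}) shows that its
non-Eisenstein local factors are very often complete intersections. These
theorems say little about the shape of an individual family. The
regularity of its coefficient ring is imposed as a hypothesis in parts of
Iwasawa theory (see for example~\cite{FO}), and the genus of the
components of the eigencurve is among the questions raised by Coleman and
Mazur in~\cite{CM}. Much is now understood about the eigencurve near
classical points (\cite{BD}) and near the boundary of weight space
(\cite{BK}, \cite{LWX}), but we know of no ordinary component in the
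literature which has been shown to have positive genus.

The closest earlier results come from Ramakrishna's method of auxiliary
primes (\cite{Ra1}). Khare and Ramakrishna (\cite{KR}) choose the tame
level so that the new ordinary Hecke algebra is a power series ring in one
variable, and so that its weight two fibre is a prescribed totally
ramified discrete valuation ring; see also \cite{CP} and~\cite{Ra2}. The
families of~\cite{KR} are therefore discs. For abstract profinite groups
it is known that every complete noetherian local ring with finite residue
field is a universal deformation ring (\cite{Do}, \cite{EM}), but the
groups used there have no connection with modular forms.

In the present paper we solve the problem for complete intersections with
an isolated singularity, when $p\ge7$ and the residue field is $\F_p$:
every such ring is the Hecke algebra of a Hida family
(Theorem~\ref{thm:main}). It follows that every elliptic curve over $\Q_p$,
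and more generally every hyperelliptic curve with a rational Weierstrass
point, becomes an irreducible component of an eigencurve once a closed
disc is removed. Thus all genera occur (Corollary~\ref{cor:genus}). It
also follows that the normalisation of a Hida family need not be regular
or factorial (Corollary~\ref{cor:rings}), and that every smooth affinoid
curve over $\Q_p$ with trivial canonical bundle is a subdomain of a Hida
family (Theorem~\ref{thm:affinoid}). The last statement may be regarded as
a form of Murphy's law, in the sense of~\cite{Va}. Finally, we construct
families of any degree $d$ prime to $p$ over weight space with Galois
group $S_d$ (Theorem~\ref{thm:Sd}).

Auxiliary primes are usually chosen to make a dual Selmer group vanish,
and this forces the deformation ring to be smooth. We instead begin by
making the ring as large as possible, so that it surjects onto
$\Lambda[[X_1,\dots,X_r]]/\m^n$. The difficulty at this stage is that the
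Chebotarev density theorem does not control the value at $\Frob_q$ of a
class which is ramified at $q$. We get around this by adding primes in
pairs, an idea due to Khare, Larsen and Ramakrishna (\cite{KLR}). In place
of their density argument, we keep $p$ candidates for one member of the
pair, and select among them once the uncontrolled value is known.

We then cut the ring down. The Steinberg condition at a new prime is a
single equation, and because the universal representation has large image,
this equation can be chosen at will modulo $\m^n$. We add as many primes
as there are generators of the ring, and we choose them to detect the dual
Selmer group. Allowing ramification at these primes then creates no new
tangent vectors, and the resulting ring is defined modulo $\m^n$ by
exactly the equations that we chose. An isolated singularity is determined
by a sufficiently deep Artinian quotient, and a modularity lifting theorem
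identifies the deformation ring with a Hecke algebra.

Since only finitely many primes are added, the method controls only an
Artinian quotient, and this sets its limits. It cannot produce a
prescribed singularity in characteristic zero, which an arbitrarily small
perturbation would destroy. For the same reason it prescribes the map to
weight space only to finite precision. We obtain no bound on the tame
level, and we prove nothing about components of positive slope.

\section{Preliminaries}
\subsection{}
Fix a prime $p\ge7$. Write $\epsilon$ for the $p$-adic cyclotomic
character, $\omega$ for its reduction, and $[a]$ for the Teichm\"uller
lift of $a\in\F_p^\times$. Frobenius elements are arithmetic. We write
$G_v\supset I_v$ for decomposition and inertia groups, and $G_S$ for the
Galois group of the maximal extension of $\Q$ unramified outside $S$.

Let $\Lambda=\Z_p[[T]]$. Define $\kappa:G_\Q\to\Lambda^\times$ by
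$\kappa(\sigma)=(1+T)^s$, where
$\epsilon(\sigma)=[\omega(\sigma)](1+p)^s$, and put
$\delta=\epsilon\kappa$. For $k\equiv2\pmod{p-1}$, the \emph{weight $k$
specialisation} $T\mapsto(1+p)^{k-2}-1$ takes $\delta$ to
$\epsilon^{k-1}$.

Throughout the paper, $\rhobar:G_\Q\to\GL_2(\F_p)$ is a modular
representation such that:
\begin{itemize}
\item $\rhobar$ is surjective, and $\det\rhobar=\omega$;
\item $\rhobar|_{G_p}\cong\smat{\omega\eta^{-1}}{*}{0}{\eta}$, where $\eta$
is unramified and $\eta^2\neq1$;
\item $\rhobar(I_l)$ is unipotent for all $l\ne p$.
\end{itemize}
Let $N$ be the product of the primes $l\neq p$ at which $\rhobar$ ramifies.

\begin{lem}
Such a representation exists for every $p\ge7$.
\end{lem}
\begin{proof}
By Deuring's theorem there is an elliptic curve over $\F_p$ with trace of
Frobenius $2$. The equation $y^2+xy=x^3+ax+b$ has invariants $c_4=1-48a$
and $c_6=-1+72a-864b$, so this curve has an equation of this form. Lift $a$
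to $\Z$; then $c_4$ is prime to $6$. Lift $b$ to $\Z$ so that no prime
$l\neq p$ divides both $c_4$ and $c_6$. We obtain a semistable curve
$E/\Q$ with good reduction at $p$ and $a_p(E)=2$. For $\rhobar=E[p]$ we
have $\eta(\Frob_p)=2$. If $\rhobar$ were not surjective, then its
semisimplification would be $1\oplus\omega$ by
\cite[Proposition~21]{Se2}, and $\eta$ would be trivial. Finally, $E$ is
modular by \cite{Wi} and~\cite{TW}.
\end{proof}

Let $N'$ be a squarefree multiple of $N$ which is prime to $p$. Let
$\cF(N')$ be the set of newforms $f$ on $\Gamma_0(N')$ with coefficients
in $\Zpbar$, of weight $k>2$ with $k\equiv 2\pmod{p-1}$, such that $a_p(f)$
is a unit and $\rho_f$ lifts $\rhobar$. The weight specialisations make
$\prod_{f\in\cF(N')}\Zpbar$ a $\Lambda$-algebra, and we let $\TT(N')$ be
the subalgebra generated by the elements $(a_l(f))_f$ for $l\nmid N'p$.
This is the local factor at $\rhobar$ of the new quotient of Hida's Hecke
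algebra of tame level $N'$ and trivial tame character (\cite{Hi},
\cite[\S2]{EPW}). Its irreducible components are the Hida families of this
level and character which lift $\rhobar$. Their rigid generic fibres are
irreducible components of the eigencurve of tame level $N'$ (\cite{CM},
\cite{Bu}).

Let $\cC$ be the category of complete noetherian local $\Lambda$-algebras
with residue field $\F_p$. By a \emph{lift} of $\rhobar$, or of
$\rhobar|_{G_v}$, we mean a continuous lift with determinant $\delta$ to
an object of $\cC$. A surjection in $\cC$ is \emph{small} if its kernel
has order $p$. We write $\F_p[e]$ for the dual numbers. Put
$M=\ad^0\rhobar$ and $M^*=M(1)$. These modules are absolutely irreducible,
and the trace form identifies $M^*$ with the Tate dual of $M$.

\subsection{Nice primes}
Following \cite{KLR}, we call a prime $q\nmid Np$ \emph{nice} if
$q\not\equiv\pm1\pmod p$ and $\rhobar(\Frob_q)$ has eigenvalues $q$ and
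$1$. Choose generators $\phi$, $\tau$ of the tame quotient of $G_q$, with
$\phi$ a Frobenius element, $\tau$ a generator of inertia, and
$\phi\tau\phi^{-1}=\tau^q$. The following lemma goes back to Ramakrishna
(cf.~\cite{Ra1}).

\begin{lem}\label{lem:nice}
Let $q$ be nice, and let $\rho:G_q\to\GL_2(B)$ be a lift. Then $\rho$ is
tame, and in a suitable basis
\[
\rho(\phi)=\begin{pmatrix}\alpha&0\\0&\beta\end{pmatrix},\qquad
\rho(\tau)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
(\alpha/\beta-q)\,t=0,
\]
where $\alpha\equiv q$, $\beta\equiv1$ and $t\equiv0$ modulo $\m_B$.
\end{lem}
\begin{proof}
The group $\rho(I_q)$ is pro-$p$, so $\rho$ is tame. Diagonalise
$\rho(\phi)$. We may assume that $B$ is Artinian, and by induction that
$\rho(\tau)=\smat1t01+Z$, where the entries of $Z$ lie in the kernel of a
small surjection. Then $\rho(\tau)^q=\smat1{qt}01+qZ$. Comparing this with
$\rho(\phi\tau\phi^{-1})$ gives $(q-1)Z_{11}=(q-1)Z_{22}=0$ and
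$(q-q^{-1})Z_{21}=0$. So these three entries vanish, and we may absorb
$Z_{12}$ into $t$. The upper right entry gives the stated relation.
\end{proof}

We put $x_q(\rho)=\alpha/\beta-q\in\m_B$, which does not depend on any
choices, and we say that $\rho$ is \emph{special} if $x_q(\rho)=0$. A
special lift is allowed to be unramified.

We have $M|_{G_q}=\F_p(1)\oplus\F_p\oplus\F_p(-1)$. So $H^0(G_q,M)$ has
dimension one, and $H^1(G_q,M)$ is the direct sum of the ramified line
$L_q=H^1(G_q,\F_p(1))$ and the unramified line $H^1(G_q,\F_p)$. For
$h\in H^1(G_q,M)$, let $x_q(h)\in\F_p$ be the upper left entry of $h(\phi)$
in a basis with $\rhobar(\phi)=\diag(q,1)$. The linear form $x_q$ has
kernel $L_q$, and
\begin{equation}\label{eq:tangent}
x_q\bigl((1+eh)\rhobar\bigr)=2q\,x_q(h)\,e .
\end{equation}
The group $H^1_\ur(G_q,M^*)=M^*/(\phi-1)M^*$ also has dimension one.

\subsection{Deformation rings}
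Let $Q$ be a finite set of nice primes, and let $S_Q$ consist of $Q$ and
the places dividing $Np\infty$. A lift $\rho$ of $\rhobar$ is \emph{of
type $Q$} if it is unramified outside $S_Q$, and
\begin{itemize}
\item $\rho|_{G_p}\cong\smat{\delta\chi^{-1}}{*}{0}{\chi}$ for an
unramified character $\chi$ lifting $\eta$;
\item $\tr\rho=2$ on $I_l$ for each $l|N$;
\item $\rho|_{G_q}$ is special for each $q\in Q$.
\end{itemize}
These are standard deformation conditions (\cite{Wi}, \cite{Ra1},
\cite{Ta}), and there is a universal deformation ring $R_Q\in\cC$ of type
$Q$. It is topologically generated over $\Lambda$ by traces of Frobenius
elements (\cite{Ma}).

Each local condition is liftable along small surjections. At $p$ this
holds because $H^2(G_p,\omega\eta^{-2})=0$. At $l|N$, a generator of tame
inertia acts in a suitable basis by $\smat1101$, and Frobenius acts by
$\smat{l\psi}{b}{0}{\psi}$, where $\psi$ is fixed by the determinant and $b$
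is free. At $q\in Q$ it is clear from Lemma~\ref{lem:nice}. Let
$L_v\subset H^1(G_v,M)$ be the tangent space of the condition at $v$, with
$L_\infty=0$. Then $\dim L_v-\dim H^0(G_v,M)$ is $1$ for $v=p$, is $-1$ for
$v=\infty$, and is $0$ otherwise. We write
$\Sel_Q\subset H^1(G_{S_Q},M)$ and $\Sel_Q^*\subset H^1(G_{S_Q},M^*)$ for
the Selmer groups defined by the $L_v$ and by their annihilators
$L_v^\perp$. The first is dual to the relative cotangent space
$\m_{R_Q}/(\m_\Lambda,\m_{R_Q}^2)$.

We will use two consequences of Poitou--Tate duality. Let
$\Sigma\supset S_\emptyset$ be finite, choose any subspaces
$L'_v\subset H^1(G_v,M)$ for $v\in\Sigma$, and let $\Sel'$ and
$\Sel'^{*}$ be the resulting Selmer and dual Selmer groups. Firstly, by
\cite[Theorem~2.19]{DDT},
\begin{equation}\label{eq:wiles}
\dim\Sel'-\dim\Sel'^{*}=\sum_{v\in\Sigma}\bigl(\dim L'_v-\dim H^0(G_v,M)\bigr).
\end{equation}
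In particular $\dim\Sel_Q=\dim\Sel_Q^*$. Secondly, given classes
$z_v\in H^1(G_v,M)$, there is an $h\in H^1(G_\Sigma,M)$ with
$h_v\in z_v+L'_v$ for all $v\in\Sigma$ if and only if
\begin{equation}\label{eq:PT}
\sum_{v\in\Sigma}\langle z_v,\xi\rangle_v=0\quad\text{for all }\xi\in\Sel'^{*}.
\end{equation}
The same criterion holds with $M$ and $M^*$ interchanged.

\begin{defn}
The set $Q$ is \emph{large} if the map
$H^1(G_{S_Q},M^*)\to\bigoplus_{v\in S_Q}H^1(G_v,M^*)$ is injective.
\end{defn}

A set containing a large set is large. If $Q$ is large, then by duality
$H^2(G_{S_Q},M)$ injects into $\bigoplus_{v\in S_Q}H^2(G_v,M)$. Hence a
lift of type $Q$ can be lifted along any small surjection to a
representation of $G_{S_Q}$, although the result need not be of type $Q$.
We recall the usual consequence (\cite{Ma}, \cite{Boc}).

\begin{lem}\label{lem:dim}
If $Q$ is large, then $\dim R_Q\ge2$.
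\end{lem}
\begin{proof}
Write $R_Q=P/I$, where $P=\Lambda[[Y_1,\dots,Y_s]]$ and $s=\dim\Sel_Q$.
Put $V=I/\m_PI$. The universal representation lifts to a representation of
$G_{S_Q}$ over $P/\m_PI$. Its failure to be of type $Q$ is measured by an
element of $C\otimes V$, where $C$ is the cokernel of
$H^1(G_{S_Q},M)\to\bigoplus_vH^1(G_v,M)/L_v$. By \eqref{eq:PT} we have
$\dim C\le s$. A nonzero element of the kernel of the induced map
$V^\vee\to C$ would give a small surjection $B\to R_Q$ which has a section
and is an isomorphism on relative cotangent spaces. This is impossible, as
the section would be surjective. So $I$ has at most $s$ generators.
\end{proof}

\section{Lifting to truncated power series rings}
\subsection{}
In this section we show that the rings $R_Q$ have arbitrarily large
Artinian quotients.

\begin{thm}\label{thm:large}
For any $r\ge1$ and $n\ge2$, there is a large set $Q$ and a surjection of
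$\Lambda$-algebras $R_Q\to\Lambda[[X_1,\dots,X_r]]/\m^n$.
\end{thm}

All of our auxiliary primes will be supplied by the following lemma.

\begin{lem}\label{lem:cheb}
Let $S\supset S_\emptyset$ be finite, let $\rho:G_S\to\GL_2(B)$ be a lift
with $B$ Artinian, and let $x\in\m_B$. Assume either that $x=0$ or that
$\rho(G_{\Q^\ab})=\SL_2(B)$. Let $H\subset H^1(G_\Q,M)$ and
$\Xi\subset H^1(G_\Q,M^*)$ be finite dimensional subspaces, such that no
nonzero element of $H$ is unramified outside $S$. Let $\lambda:H\to\F_p$
and $\mu:\Xi\to\F_p$ be linear forms.

Then there are infinitely many nice primes $q\notin S$ at which $H$ and
$\Xi$ are unramified, and for which there is an isomorphism
$y_q:H^1_\ur(G_q,M^*)\to\F_p$ with
\[
x_q(\rho)=x,\qquad x_q|_H=\lambda,\qquad y_q|_\Xi=\mu .
\]
\end{lem}
\begin{proof}
Choose $m\ge1$ with $p^mB=0$, and let $K$ be the field cut out by $\rho$
and $\epsilon\bmod p^m$. The kernel of $\Gal(K/\Q)\to\GL_2(\F_p)$ is a
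$p$-group, so the scalar matrix $2$ has a lift of order prime to $p$. The
image of this lift under $\rho$ is the scalar $[2]$, so it is central in
$\Gal(K/\Q)$. It acts trivially on $M$, and by $4\neq1$ on $M^*$. Hence
$M\not\cong M^*$, and $H^1(\Gal(K/\Q),M^*)=0$. Thus restriction to $G_K$
is injective on $\Xi$. It is also injective on $H$, because $K$ is
unramified outside $S$.

Choose cocycles $h_1,\dots,h_a$ and $\xi_1,\dots,\xi_b$ representing bases
of $H$ and $\Xi$. They define a $G_\Q$-equivariant homomorphism
$G_K\to M^a\oplus(M^*)^b$. If this were not surjective, its image would be
killed by a nonzero equivariant map to $M$ or to $M^*$. By absolute
irreducibility, a nontrivial linear combination of the $h_i$ or of the
$\xi_j$ would then vanish on $G_K$. So it is surjective.

Choose $\sigma_0\in G_\Q$ with $\rhobar(\sigma_0)=\diag(2,1)$, whose image
in $\Gal(K/\Q)$ has order prime to $p$. Then
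$\epsilon(\sigma_0)\equiv[2]\pmod{p^m}$, and
$\rho(\sigma_0)=\diag([2],1)$ in a suitable basis. Let $u\in1+\m_B$ satisfy
$[2](u^2-1)=x$. By hypothesis there is a $\sigma_1\in G_{\Q^\ab}$ with
$\rho(\sigma_1)=\diag(u,u^{-1})$ in this basis. For $\gamma\in G_K$, put
$\sigma=\gamma\sigma_1\sigma_0$. We have
$h_i(\sigma)=h_i(\gamma)+h_i(\sigma_1\sigma_0)$, and similarly for the
$\xi_j$. We may therefore choose $\gamma$ so that $h_i(\sigma)$ has upper
left entry $\lambda(h_i)$, and so that $\xi_j(\sigma)$ maps to
$\mu(\xi_j)$ under a fixed isomorphism
$M^*/(\sigma_0-1)M^*\cong\F_p$.

By the Chebotarev density theorem, infinitely many primes $q$ are
unramified with Frobenius element $\sigma$ in the extension of $K$ cut out
by the cocycles, which is Galois over $\Q$. Such a prime satisfies
$q\equiv[2]\pmod{p^m}$. So it is nice, and $x_q(\rho)=[2]u^2-[2]=x$.
\end{proof}

The next proposition is a form of the two prime argument of~\cite{KLR}.

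\begin{prop}\label{prop:pair}
Let $Q$ be a finite set of nice primes, and put $S=S_Q$. Let
$\rho:G_S\to\GL_2(B)$ be a lift with $B$ Artinian, and let
$z_v\in H^1(G_v,M)$ for $v\in S$. Then there are nice primes
$q,q'\notin S$ and a class $h\in H^1(G_{S\cup\{q,q'\}},M)$ such that:
\begin{enumerate}
\item at both $q$ and $q'$, the lift $\rho$ is special and every class in
$\Sel_Q$ is trivial;
\item $h_v\in z_v+L_v$ for $v\in S$, and $h_v\in L_v$ for $v=q,q'$;
\item $h$ is ramified at $q$.
\end{enumerate}
\end{prop}
\begin{proof}
Replace $\rho$ by its fibre product over $\rhobar$ with the lifts
$(1+ef)\rhobar$, where $f$ runs over a basis of $\Sel_Q$. By
\eqref{eq:tangent}, condition (1) then holds at any nice prime outside $S$
at which $\rho$ is special. Every prime chosen below comes from
Lemma~\ref{lem:cheb} with $x=0$, and so has this property.

Choose distinct primes $q_c$, indexed by $c\in\F_p$, at which every class
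in $\Sel_Q^*$ is trivial. Apply the criterion \eqref{eq:PT} and its dual
to $S\cup\{q_c\}$, using the unramified condition at $q_c$. Since both
$\Sel^*_Q$ and $\Sel_Q$ vanish at $q_c$, we obtain classes
\[
h_c\in H^1(G_{S\cup\{q_c\}},M),\qquad \xi_c\in H^1(G_{S\cup\{q_c\}},M^*)
\]
which are ramified at $q_c$, and which lie in $L_v$ and $L_v^\perp$
respectively for $v\in S$. As $\xi_c$ is ramified, it pairs nontrivially
with the line $H^1_\ur(G_{q_c},M)$. We scale it so that
$\langle f,\xi_c\rangle_{q_c}=x_{q_c}(f)$ for $f$ in this line. Put
$m_c=x_{q_c}(h_c)$.

Let $H$ be the span of the $h_c$, and let $\Xi$ be the sum of $\Sel_Q^*$
and the lines $\F_p\xi_c$. Considering ramification at the $q_c$, we see
that the $h_c$ are independent, that this sum is direct, and that $H$
satisfies the hypothesis of Lemma~\ref{lem:cheb}. For $\xi\in\Xi$, put
$\nu(\xi)=\sum_{v\in S}\langle z_v,\xi\rangle_v$. Choose $q$ so that
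\[
y_q|_{\Sel_Q^*}=\nu|_{\Sel_Q^*},\qquad
y_q(\xi_c)=\nu(\xi_c)+c\,m_c,\qquad x_q(h_c)=1\qquad(c\in\F_p).
\]
By local duality there is a class $z_q\in H^1(G_q,M)$, necessarily
ramified, with $\langle z_q,\xi\rangle_q=-y_q(\xi)$ for all unramified
$\xi$. The first of the three displayed conditions is exactly
\eqref{eq:PT} for $S\cup\{q\}$, with the unramified condition at $q$. So
there is a class $h'\in H^1(G_{S\cup\{q\}},M)$ with $h'_v\in z_v+L_v$ for
$v\in S$, and with $h'_q-z_q$ unramified. Global reciprocity for $h'$ and
$\xi_c$ reads
\[
\nu(\xi_c)+x_{q_c}(h')-y_q(\xi_c)=0,
\]
and so $x_{q_c}(h')=c\,m_c$ for every $c$.

Now take $c=x_q(h')$, and put $q'=q_c$ and $h=h'-c\,h_c$. Then
$x_q(h)=c-c=0$ and $x_{q'}(h)=c\,m_c-c\,m_c=0$, which gives (2). Since
$h_c$ is unramified at $q$, we also have (3).
\end{proof}

We now prove Theorem~\ref{thm:large}. By Lemma~\ref{lem:cheb}, there is a
finite set $Q$ of nice primes such that every nonzero class in
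$H^1(G_{S_\emptyset},M^*)$ is nontrivial at some prime of $Q$. This set is
large. Apply Proposition~\ref{prop:pair} with $\rho=\rhobar$ and all
$z_v=0$. The group $\Sel_{Q\cup\{q,q'\}}$ contains both $\Sel_Q$ and the
new class $h$. Repeating this, we may assume that $\dim\Sel_Q\ge r$, so
that $R_Q$ surjects onto $\F_p[X_1,\dots,X_r]/(X_1,\dots,X_r)^2$.

The map from $\Lambda[[X_1,\dots,X_r]]/\m^n$ to this ring is a composite
of small surjections. Let $B\to B_0$ be one of them, with kernel generated
by $\iota$, and suppose that we have a lift $\rho_0$ of type $Q$ over
$B_0$. Since $Q$ is large, $\rho_0$ has a lift
$\rho:G_{S_Q}\to\GL_2(B)$. Since the local conditions are liftable, for
each $v\in S_Q$ there is a class $z_v$ such that $(1+\iota z_v)\rho|_{G_v}$
satisfies the condition at $v$. Apply Proposition~\ref{prop:pair} to
$\rho$ and the $z_v$. By (1) and (2), the representation $(1+\iota h)\rho$
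is a lift of $\rho_0$ of type $Q\cup\{q,q'\}$.

After finitely many steps we obtain a large set $Q$ and a map
$R_Q\to\Lambda[[X_1,\dots,X_r]]/\m^n$. It is surjective on relative
cotangent spaces, and hence surjective. \qed

\section{Realisation to finite precision}
\subsection{}
In this section we impose prescribed equations on the rings just
constructed. No assumption on the singularities is needed at this stage.

\begin{thm}\label{thm:approx}
Let $A=\Lambda[[X_1,\dots,X_r]]/(g_1,\dots,g_r)$, where $r\ge1$ and the
$g_i$ lie in the maximal ideal. For any $n\ge2$, there is a large set $Q$
and an isomorphism of $\Lambda$-algebras
$R_Q/\m_{R_Q}^n\cong A/\m_A^n$.
\end{thm}

In order to apply Lemma~\ref{lem:cheb} with $x\neq0$, we need to know that
the universal representation has large image.

\begin{lem}\label{lem:full}
Let $B$ be an Artinian quotient of some $R_Q$, and let $\rho$ be the
corresponding lift. Then $\rho(G_{\Q^\ab})=\SL_2(B)$.
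\end{lem}
\begin{proof}
The group $\Gamma=\rho(G_{\Q^\ab})$ lies in $\SL_2(B)$ and surjects onto
$\SL_2(\F_p)$. By a lemma of Boston (\cite{Bos}), a subgroup of $\SL_2(B)$
which surjects onto $\SL_2(B/\m_B^2)$ is the whole group, so we may assume
that $\m_B^2=0$. The kernel of reduction is then $M\otimes\m_B$, and
$\Gamma$ meets it in $M\otimes\ga$ for some subspace $\ga\subset\m_B$.

Suppose that $\ga\ne\m_B$. After dividing by a hyperplane containing
$\ga$, we may assume that $B$ is $\Z/p^2$ or $\F_p[e]$, and that $\Gamma$
maps isomorphically to $\SL_2(\F_p)$. The first case is excluded by
\cite[IV.3.4, Lemma~3]{Se1}. In the second case, we have
$H^1(\SL_2(\F_p),M)=0$ by \cite[Lemma~2.48]{DDT}, so after conjugation
$\rho$ and $\rhobar$ agree on $G_{\Q^\ab}$. By Schur's lemma,
$\rho=\rhobar\otimes\psi$ for a character $\psi:G_\Q\to1+e\F_p$. The
condition at $p$ shows that $\psi$ is unramified at $p$. On the other hand
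$\psi^2$ is the image of $\kappa$, which factors through an extension
totally ramified at $p$. So $\psi=1$, and $T$ maps to zero in $B$. By
universality, $R_Q\to B$ factors through $\F_p$, which contradicts its
surjectivity.
\end{proof}

We now prove Theorem~\ref{thm:approx}. Put
$B=\Lambda[[X_1,\dots,X_r]]/\m^n$. By Theorem~\ref{thm:large}, there is a
large set $Q_0$ such that $R=R_{Q_0}$ surjects onto $B$. Let
$s=\dim\Sel_{Q_0}\ge r$, and let $P=\Lambda[[X_1,\dots,X_s]]$. Choose a
surjection $P\to R$ which sends $X_1,\dots,X_r$ to lifts of the
corresponding elements of $B$, and sends $X_{r+1},\dots,X_s$ into the
kernel of $R\to B$. Let $I$ be its kernel, and put
$J=(X_{r+1},\dots,X_s)$. Then $I\subset J+\m_P^n$. We also have
$I\subset\m_\Lambda P+\m_P^2$, because $s$ is the dimension of the
relative cotangent space of $R$. Together these inclusions give
\begin{equation}\label{eq:ideal}
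I\subset\m_PJ+\m_P^n .
\end{equation}

Put $g_i=X_i$ for $r<i\le s$. Recall that $\dim\Sel^*_{Q_0}=s$. By
Lemmas~\ref{lem:cheb} and~\ref{lem:full}, applied to the universal lift
$\rho$ over $R/\m_R^n$, there are distinct nice primes
$q_1,\dots,q_s\notin Q_0$ such that:
\begin{enumerate}
\item $x_{q_i}(\rho)$ is the image of $g_i$ in $R/\m_R^n$;
\item the map $\Sel^*_{Q_0}\to\bigoplus_iH^1_\ur(G_{q_i},M^*)$ is an
isomorphism.
\end{enumerate}
We claim that $Q=Q_0\cup\{q_1,\dots,q_s\}$ has the required property.

Let $R^\sharp$ be the universal ring for deformations which are unramified
outside $S_Q$ and satisfy the usual conditions on $S_{Q_0}$, with no
condition at the $q_i$. Both $R$ and $R_Q$ are quotients of $R^\sharp$. The
dual Selmer group for this problem consists of the classes in
$\Sel^*_{Q_0}$ which are trivial at every $q_i$, so it vanishes by (2).
Each $q_i$ contributes $2-1=1$ to the right hand side of
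\eqref{eq:wiles}, and so the relative cotangent space of $R^\sharp$ has
dimension $s$. It therefore maps isomorphically to that of $R$, and
$P\to R$ lifts to a surjection $P\to R^\sharp$.

Let $\rho^\sharp$ be the universal lift over $R^\sharp$, and let
$x_i\in P$ map to $x_{q_i}(\rho^\sharp)$. Then $R_Q$ is a quotient of
$P/(x_1,\dots,x_s)$. By (1) we have $x_i-g_i\in I+\m_P^n$, and so
\eqref{eq:ideal} gives
\[
x_i\equiv g_i\pmod{\m_PJ+\m_P^n}\qquad(1\le i\le s).
\]
By Nakayama's lemma, $x_{r+1},\dots,x_s$ generate the image of $J$ in
$P/\m_P^n$. It follows that
\[
(x_1,\dots,x_s)+\m_P^n=(g_1,\dots,g_r)+J+\m_P^n .
\]
Thus $R_Q/\m_{R_Q}^n$ is a quotient of $A/\m_A^n$.

In the other direction, the surjection $R^\sharp\to R\to B\to A/\m_A^n$
kills every $x_{q_i}(\rho^\sharp)$, by (1). So it factors through a
surjection $R_Q/\m_{R_Q}^n\to A/\m_A^n$. Both rings are finite, and
therefore this map is an isomorphism. \qed

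\section{Exact realisation}
\subsection{}
We now pass from Artinian quotients to the rings themselves.

\begin{defn}
An \emph{isolated complete intersection} is a $\Z_p$-algebra
\[
A\cong\Z_p[[X_0,\dots,X_r]]/(g_1,\dots,g_r),
\]
where $r\ge0$ and the $g_i$ lie in the maximal ideal, such that the
$r\times r$ minors of $(\partial g_i/\partial X_j)$ generate an ideal of
$A$ which contains a power of $\m_A$.
\end{defn}

By the Jacobian criterion, such a ring has dimension two and is regular
away from its closed point, and $A/pA$ has dimension one. As $A$ is also
Cohen--Macaulay, it is a normal domain. Our main result is the following.

\begin{thm}\label{thm:main}
Let $A$ be an isolated complete intersection. Then there is a squarefree
multiple $N'$ of $N$, prime to $p$, and an isomorphism of $\Z_p$-algebras
$\theta:A\to\TT(N')$. Moreover, given $m\ge1$ and $t\in\m_A$ with
$A/(p,t)$ finite, we may arrange that
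$\theta^{-1}(T)\equiv t\pmod{\m_A^m}$.
\end{thm}

In particular, $\TT(N')$ consists of a single Hida family. The proof uses
the following well known version of Newton's method (cf.~\cite{To},
\cite{El}).

\begin{lem}\label{lem:newton}
Let $R$ be a noetherian $\Z_p$-algebra which is complete with respect to
an ideal $\ga$ containing $p$. Let $g=(g_1,\dots,g_r)$ be power series over
$\Z_p$ in $r+1$ variables, and let $y\in R^{r+1}$. Assume either that the
coordinates of $y$ lie in $\ga$, or that the coefficients of $g$ tend to
zero. Suppose that the $r\times r$ minors of the Jacobian matrix of $g$ at
$y$ generate an ideal containing $\ga^c$, and that
$g(y)\equiv0\pmod{\ga^n}$ for some $n>2c$. Then there is a
$y'\equiv y\pmod{\ga^{n-c}}$ with $g(y')=0$.
\end{lem}
\begin{proof}
Let $D:R^{r+1}\to R^r$ be the Jacobian matrix at $y$. By Cramer's rule its
image contains $\ga^cR^r$, so there is a $w\equiv0\pmod{\ga^{n-c}}$ with
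$Dw=-g(y)$. Then $g(y+w)$ vanishes modulo $\ga^{2n-2c}$, and hence modulo
$\ga^{n+1}$. Since $n-c>c$, Nakayama's lemma shows that the ideal of
minors at $y+w$ still contains $\ga^c$. Now iterate and pass to the limit.
\end{proof}

\begin{prop}\label{prop:RT}
Suppose that $R_Q$ is a two-dimensional domain which is finite over
$\Lambda$, and put $N'=N\prod_{q\in Q}q$. Then $R_Q\cong\TT(N')$ as
$\Lambda$-algebras.
\end{prop}
\begin{proof}
Let $f\in\cF(N')$. After conjugation, $\rho_f$ is a lift of $\rhobar$ to an
order with residue field $\F_p$ in a $p$-adic field. It satisfies the
condition at $p$ because $f$ is ordinary. It satisfies the conditions at
the primes dividing $N'$ by local-global compatibility (\cite{Ca}),
because $f$ is an unramified twist of Steinberg there. We obtain a map
$R_Q\to\prod_f\Zpbar$. As $R_Q$ is finite over $\Lambda$, it is generated
over $\Lambda$ by traces of Frobenius elements, so the image of this map
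is $\TT(N')$.

Let $k>2$ with $k\equiv2\pmod{p-1}$. The map $\Lambda\to R_Q$ is finite and
injective, so the weight $k$ specialisation extends to a map
$R_Q\to\Zpbar$. The corresponding representation $\rho$ is a finitely
ramified ordinary lift of $\rhobar$ with determinant $\epsilon^{k-1}$. By
\cite[Theorem~0.2]{Wi} and \cite{TW}, any such lift is of the form
$\rho_f$ for a newform $f$ of weight $k$; here we use that $\rhobar$ is
modular, surjective, ordinary with distinct diagonal characters at $p$,
and reducible on $G_l$ for $l|N$. The character of $f$ is trivial. As $k>2$,
the representation $\rho|_{G_p}$ is crystalline, so by \cite{Sa} the level
of $f$ is prime to $p$ and $a_p(f)$ is a unit.

At each prime dividing $N'$, inertia acts unipotently. It acts
nontrivially at the primes dividing $N$. It also acts nontrivially at
$q\in Q$, since otherwise the roots of the Hecke polynomial of $f$ at $q$
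would have ratio $q$, contrary to Deligne's bound. By \cite{Ca}, the level
of $f$ is $N'$, and so $f\in\cF(N')$.

Letting $k$ vary, we see that the kernel of $R_Q\to\TT(N')$ lies in
infinitely many primes of height one. As $R_Q$ is a noetherian domain, the
kernel is zero.
\end{proof}

We now prove Theorem~\ref{thm:main}. If $t$ is not given, choose any $t$
with $A/(p,t)$ finite. Make $A$ into a $\Lambda$-algebra by $T\mapsto t$.
If $\tilde t$ is a power series representing $t$, then
\[
A=\Lambda[[X_0,\dots,X_r]]/(T-\tilde t,g_1,\dots,g_r),
\]
which has the form required in Theorem~\ref{thm:approx}. Choose $c\ge1$
such that $\m_A^c$ is contained both in $(p,t)$ and in the ideal of
minors, and let $n>\max(2c,c+m)$. We obtain a large set $Q$ and an
isomorphism of $\Lambda$-algebras $A/\m_A^n\cong R/\m_R^n$, where $R=R_Q$.

Let $y\in R^{r+1}$ lift the images of $X_0,\dots,X_r$. Then
$g(y)\equiv0\pmod{\m_R^n}$. By Nakayama's lemma, $\m_R^c$ is contained both
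in $(p,T)$ and in the ideal of minors at $y$. The first inclusion shows
that $R$ is finite over $\Lambda$. The second allows us to apply
Lemma~\ref{lem:newton}, which gives a homomorphism of $\Z_p$-algebras
$\theta:A\to R$ agreeing with our isomorphism modulo $\m^{n-c}$. Since
$n-c\ge2$, the map $\theta$ is surjective. But $A$ is a domain of
dimension two, while $\dim R\ge2$ by Lemma~\ref{lem:dim}, so $\theta$ is an
isomorphism. We have $\theta(t)\equiv T\pmod{\m_R^{n-c}}$, and the theorem
follows from Proposition~\ref{prop:RT}. \qed

\section{Components of the eigencurve}
\subsection{}
In this section we apply Theorem~\ref{thm:main} to particular rings. The
rigid generic fibre of an isolated complete intersection is the zero locus
of the $g_i$ in the open unit polydisc, and by the theorem it is
isomorphic to an ordinary irreducible component of an eigencurve.

\begin{cor}\label{cor:genus}
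Let $C/\Q_p$ be the smooth projective curve with affine equation
$y^2=f(x)$, where $f$ is monic and separable of degree $2g+1$. Then there
is a closed disc $D$ around the point at infinity such that
$C^{\mathrm{an}}\setminus D$ is isomorphic to an ordinary irreducible
component of the eigencurve of some squarefree tame level. In particular,
there are ordinary components of every genus $g\ge0$.
\end{cor}
\begin{proof}
For large $m$, the polynomial $F(X)=p^{2m(2g+1)}f(X/p^{2m})$ lies in
$\Z_p[X]$ and is congruent to $X^{2g+1}$ modulo $p$. Let
$A=\Z_p[[X,Y]]/(Y^2-F(X))$. Its ideal of minors contains $Y$, $F$ and
$F'$, and therefore the nonzero discriminant of $F$. So $A$ is an isolated
complete intersection. Its generic fibre is the locus $|X|<1$ in
$C^{\mathrm{an}}$. In the coordinates $u=1/X$ and $v=Y/X^{g+1}$, the
complement is given by $|u|\le1$ and $v^2=u^{2g+2}F(1/u)$. The right hand
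side is a polynomial congruent to $u$ modulo $p$, so $v$ identifies the
complement with the closed unit disc.
\end{proof}

\begin{cor}\label{cor:rings}
There are Hida families whose Hecke algebras are normal and have
arbitrarily large embedding dimension. For each $m\ge1$, there is a Hida
family whose Hecke algebra is normal with divisor class group $\Z/m$, and
whose generic fibre is an annulus.
\end{cor}
\begin{proof}
For the first statement, take $g_i=X_i^2-X_0^2-ip^2$ for $1\le i\le r$. Up
to units, the minors are the products of all but one of the variables. If
they all lie in a prime ideal of $A$, then so do two of the variables.
The equations then show that this prime contains $p$, and hence all the
variables. So $A$ is an isolated complete intersection, of embedding
dimension $r+2$. For the second statement, take $\Z_p[[X,Y]]/(XY-p^m)$.
\end{proof}

By adjunction, a smooth open subset of the generic fibre of a complete
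intersection has trivial canonical bundle. For affinoids there is no
further constraint.

\begin{thm}\label{thm:affinoid}
Let $U$ be a smooth affinoid of pure dimension one over $\Q_p$ such that
$\Omega^1_U$ is free. Then $U$ is isomorphic to an affinoid subdomain of an
ordinary irreducible component of the eigencurve of some squarefree tame
level.
\end{thm}
\begin{proof}
We first write $U$ as a complete intersection. Embed $U$ in a closed
polydisc of dimension $a$, and regard this as a coordinate hyperplane in a
polydisc of dimension $a+1$. Let $I$ be the ideal of $U$ in the latter.
Then $I/I^2$ is the sum of the original conormal module and a free module
of rank one. Since $\Omega^1_U$ is free of rank one, the split conormal
sequence shows that $I/I^2$ is free of rank $a$. Lift a basis to
$f_1,\dots,f_a\in I$. By Nakayama's lemma there is a $b\in1+I$ with
$bI\subset(f_1,\dots,f_a)$. Adding a variable $z$ and the equation $zb=1$,
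and rescaling the equations, we obtain a presentation
\[
\mathcal{O}(U)=\Q_p\langle x_0,\dots,x_r\rangle/(f_1,\dots,f_r),\qquad
f_i\in\Z_p\langle x\rangle,\quad r=a+1 .
\]

As $U$ is smooth, the $f_i$ and the $r\times r$ minors of their Jacobian
matrix generate an ideal of $\Z_p\langle x\rangle$ containing $p^c$ for
some $c\ge1$. Fix $n>2c$, and suppose that $F_i\equiv f_i\pmod{p^n}$.
Lemma~\ref{lem:newton}, with $\ga=(p)$, gives homomorphisms in both
directions between $\Z_p\langle x\rangle/(f)$ and
$\Z_p\langle x\rangle/(F)$, each of which is the identity modulo $p$. The
two composites are surjective endomorphisms of noetherian rings, so these
homomorphisms are isomorphisms.

We may therefore assume that the $f_i$ are polynomials. Choose $d$ prime
to $p$ and greater than their degrees, and put
\[
F_i=f_i+p^n(x_i^d-x_0^d)+p^nb_i,\qquad b_i\in\Z_p .
\]
By generic smoothness, we can choose the $b_i$ so that the $F_i$ and the
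$r\times r$ minors of their Jacobian matrix generate the unit ideal of
$\Q_p[x]$. Let $m>n$, and put $g_i(X)=p^{md-n}F_i(X/p^m)$. Then
$g_i\in\Z_p[X]$ and $g_i\equiv X_i^d-X_0^d\pmod p$. The ideal of minors in
$A=\Z_p[[X]]/(g)$ contains a power of $p$, and modulo $p$ it contains
$(X_1\cdots X_r)^{d-1}$. So any prime containing it is maximal, and $A$ is
an isolated complete intersection. The subdomain of its generic fibre on
which all $|X_j|\le|p^m|$ is the zero locus of the $F_i$ in the closed unit
polydisc, and this is isomorphic to $U$.
\end{proof}

Every smooth rigid curve over $\Q_p$ has an admissible covering by
affinoids to which the theorem applies. It also applies to a formal lift
of any smooth affine curve over $\F_p$ with trivial canonical bundle. Thus
every smooth curve over $\F_p$ is birational to the reduction of an
affinoid in a Hida family.

\section{The map to weight space}
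Finally, we use the last assertion of Theorem~\ref{thm:main} to show that
a Hida family which is a disc can still be a highly non-solvable cover of
weight space.

\begin{thm}\label{thm:Sd}
Let $d\ge2$ be prime to $p$. There is a squarefree level $N'$ such that
$\TT(N')$ is isomorphic to $\Z_p[[X]]$, is free of rank $d$ over $\Lambda$,
and the Galois closure of $\Frac\TT(N')$ over $\Frac\Lambda$ has Galois
group $S_d$.
\end{thm}
\begin{proof}
Apply Theorem~\ref{thm:main} to $A=\Z_p[[X]]$ and $t=X^d-dp^{d-1}X$, with
$m>d$. The weight map is then $T=w(X)$, where
$w\equiv t\pmod{(p,X)^m}$. Modulo $p$, the series $w$ has order $d$ and its
derivative $w'$ has order $d-1$. So $A$ is free of rank $d$ over $\Lambda$,
and $w'$ has exactly $d-1$ zeros in the open unit disc. The critical
points of $t$ are the $p\zeta$ with $\zeta^{d-1}=1$, and its critical
values $(1-d)p^d\zeta$ are distinct. Hence, if $m$ is large, the zeros of
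$w'$ are simple and have distinct images under $w$.

Let $W=W(\overline{\F}_p)$, and let $G\subset S_d$ be the Galois group of
the Galois closure of $\Frac W[[X]]$ over $\Frac W[[T]]$. It is a
transitive subgroup of the Galois group in the statement. The different of
$W[[X]]$ over $W[[T]]$ is generated by $w'$, which is prime to $p$. By the
previous paragraph, the inertia group at each height one prime of $W[[T]]$
is therefore trivial or generated by a transposition. These inertia groups
generate $G$, by purity of the branch locus, because $W[[T]]$ is regular
and strictly henselian. A transitive subgroup of $S_d$ generated by
transpositions is equal to $S_d$.
\end{proof}

\begin{thebibliography}{LWX}

\bibitem[BD]{BD} J.~Bella\"iche and M.~Dimitrov, \emph{On the eigencurve at
classical weight 1 points}, Duke Math. J. \textbf{165} (2016).

\bibitem[B\"oc]{Boc} G.~B\"ockle, \emph{Presentations of universal
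deformation rings}, in $L$-functions and Galois representations, London
Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem[Bos]{Bos} N.~Boston, Appendix to B.~Mazur and A.~Wiles, \emph{On
$p$-adic analytic families of Galois representations}, Compositio Math.
\textbf{59} (1986).

\bibitem[Bu]{Bu} K.~Buzzard, \emph{Eigenvarieties}, in $L$-functions and
Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem[BK]{BK} K.~Buzzard and L.~J.~P.~Kilford, \emph{The 2-adic
eigencurve at the boundary of weight space}, Compos. Math. \textbf{141}
(2005).

\bibitem[CP]{CP} M.~Camporino and A.~Pacetti, \emph{Congruences between
modular forms modulo prime powers}, Rev. Mat. Iberoam. \textbf{34} (2018).

\bibitem[Ca]{Ca} H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques
associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm.
Sup. \textbf{19} (1986).

\bibitem[CM]{CM} R.~Coleman and B.~Mazur, \emph{The eigencurve}, in Galois
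representations in arithmetic algebraic geometry, London Math. Soc.
Lecture Note Ser. 254, 1998.

\bibitem[DDT]{DDT} H.~Darmon, F.~Diamond and R.~Taylor, \emph{Fermat's last
theorem}, in Elliptic curves, modular forms and Fermat's last theorem,
International Press, 1997.

\bibitem[Do]{Do} K.~Dorobisz, \emph{The inverse problem for universal
deformation rings and the special linear group}, Trans. Amer. Math. Soc.
\textbf{368} (2016).

\bibitem[EM]{EM} T.~Eardley and J.~Manoharmayum, \emph{The inverse
deformation problem}, Compos. Math. \textbf{152} (2016).

\bibitem[El]{El} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients
dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6}
(1973).

\bibitem[EPW]{EPW} M.~Emerton, R.~Pollack and T.~Weston, \emph{Variation of
Iwasawa invariants in Hida families}, Invent. Math. \textbf{163} (2006).

\bibitem[FO]{FO} O.~Fouquet and T.~Ochiai, \emph{Control theorems for
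Selmer groups of nearly ordinary deformations}, J. Reine Angew. Math.
\textbf{666} (2012).

\bibitem[Hi]{Hi} H.~Hida, \emph{Galois representations into
$\GL_2(\Z_p[[X]])$ attached to ordinary cusp forms}, Invent. Math.
\textbf{85} (1986).

\bibitem[KLR]{KLR} C.~Khare, M.~Larsen and R.~Ramakrishna,
\emph{Constructing semisimple $p$-adic Galois representations with
prescribed properties}, Amer. J. Math. \textbf{127} (2005).

\bibitem[KR]{KR} C.~Khare and R.~Ramakrishna, \emph{Lifting torsion Galois
representations}, Forum Math. Sigma \textbf{3} (2015); arXiv:1409.1834.

\bibitem[LWX]{LWX} R.~Liu, D.~Wan and L.~Xiao, \emph{The eigencurve over
the boundary of weight space}, Duke Math. J. \textbf{166} (2017).

\bibitem[Ma]{Ma} B.~Mazur, \emph{An introduction to the deformation theory
of Galois representations}, in Modular forms and Fermat's last theorem,
Springer, 1997.

\bibitem[Ra1]{Ra1} R.~Ramakrishna, \emph{Deforming Galois representations
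and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math.
\textbf{156} (2002).

\bibitem[Ra2]{Ra2} R.~Ramakrishna, \emph{Maps to weight space in Hida
families}, Indian J. Pure Appl. Math. \textbf{45} (2014).

\bibitem[Sa]{Sa} T.~Saito, \emph{Modular forms and $p$-adic Hodge theory},
Invent. Math. \textbf{129} (1997).

\bibitem[Se1]{Se1} J.-P.~Serre, \emph{Abelian $l$-adic representations and
elliptic curves}, Benjamin, 1968.

\bibitem[Se2]{Se2} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des
points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15}
(1972).

\bibitem[Ta]{Ta} R.~Taylor, \emph{On icosahedral Artin representations,
II}, Amer. J. Math. \textbf{125} (2003).

\bibitem[TW]{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of
certain Hecke algebras}, Ann. of Math. \textbf{141} (1995).

\bibitem[To]{To} J.-C.~Tougeron, \emph{Id\'eaux de fonctions
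diff\'erentiables}, Springer, 1972.

\bibitem[Va]{Va} R.~Vakil, \emph{Murphy's law in algebraic geometry:
badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006).

\bibitem[Wi]{Wi} A.~Wiles, \emph{Modular elliptic curves and Fermat's last
theorem}, Ann. of Math. \textbf{141} (1995).

\end{thebibliography}
\end{document}
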